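\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dimH}{\dim_{\mathrm H}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Zero measure Cantor spectra for one-dimensional quasicrystals of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
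\maketitle

\begin{abstract}
We consider Schr\"odinger operators on $\R$ whose potentials are measures assembled from finitely many pieces according to a subshift of topological entropy $h$. We show that the part of the spectrum where all Lyapunov exponents exceed $g$ has Hausdorff dimension at most $h/g$. It follows that aperiodic potentials generated by a minimal subshift with zero entropy and at most countably many ergodic measures have Cantor spectrum of zero Lebesgue measure. Boshernitzan's condition is not needed, the pieces are arbitrary, and the same result holds on $\Z$. Examples show that neither the assumption on the entropy nor the one on the ergodic measures can be omitted.
\end{abstract}

\section{Introduction}

Cantor spectrum of Lebesgue measure zero is one of the characteristic features of one-dimensional quasicrystals. It was first proved for the Fibonacci and Sturmian operators on $\Z$ by means of trace maps \cite{Suto,BIST}. Lenz \cite{Lenz} later derived it from Kotani theory and uniformity of the transfer matrices, and Damanik and Lenz \cite{DL1,DL2} obtained uniformity for all minimal subshifts satisfying Boshernitzan's condition (B). The continuum theory is due to Damanik, Fillman and Gorodetski \cite{DFG} and, for potentials which are measures, to Lenz, Seifert and Stollmann \cite{LSS}. The main theorem of \cite{LSS} gives zero measure Cantor spectrum for aperiodic potentials generated by a minimal subshift with (B), if the pieces have no atoms and at most one of them is a multiple of Lebesgue measure.

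Condition (B) has remained the basic hypothesis since then, see e.g.\ \cite{CDFG} for special codings of almost every translation of the two-torus and \cite{BandSofer} for metric graphs. Beyond (B), zero measure is known for particular families such as simple Toeplitz subshifts \cite{LQ,GLNS}. The condition is restrictive: it forces the number $p(n)$ of words of length $n$ to satisfy $\liminf p(n)/n<\infty$, and it fails even for some Arnoux--Rauzy subshifts and codings of circle rotations. Zero measure has been expected for all aperiodic strictly ergodic subshifts \cite[Section 5]{Dam}. Avila, Damanik and Zhang \cite{ADZ} showed that minimality and aperiodicity alone do not suffice. Under polynomial bounds on complexity and transitivity they proved the weaker statement that the density of states is singular. Bounds on the measure of the spectrum at large coupling are given in \cite{Zhang}.

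Our purpose is to replace (B) by a condition on the entropy. We deal with
\[ -\Delta+\omega \quad\text{in } L_2(\R), \]
where $\omega$ is built from arbitrary finite signed measures, point interactions included. The main result, Theorem \ref{thm:main}, says that \emph{for aperiodic potentials the spectrum has Lebesgue measure zero whenever the subshift has zero entropy and at most countably many ergodic measures}. This covers all minimal subshifts with $\liminf p(n)/n<\infty$, as well as all nontrivial codings of minimal torus translations and skew-shifts by sets with negligible boundary, in any dimension and without arithmetic conditions. To our knowledge the result is new on $\Z$ as well. The expectation mentioned above is thus correct for zero entropy. We also show that it is false in general.

We do not prove uniformity at every energy. Instead we start from a bounded solution. If the Lyapunov exponents are positive, this solution has to rise and fall exponentially again and again, which produces a nested family of high peaks. A given word supports a high peak only at very few energies. Counting words on all scales simultaneously, we find that at most energies the total height of the peaks per letter is bounded in terms of the entropy. Playing the number of words against the sensitivity of solutions to the energy is an idea from \cite{ADZ}, where it is used on one scale at a time. The zeros of the Lyapunov exponents are then handled by the theories of Kotani \cite{Kot1,Kot2} and Remling \cite{Rem}, as in \cite{KLS,LSS}.

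Section \ref{sec:op} fixes the setting. Peaks of solutions are studied in Section \ref{sec:peaks} and counted in Section \ref{sec:count}. Section \ref{sec:spec} describes the spectrum in terms of Lyapunov exponents, and Section \ref{sec:zeros} shows that each exponent is positive almost everywhere. The main theorem, its discrete version and applications are in Section \ref{sec:cantor}. The appendix contains the two counterexamples.

\section{Schr\"odinger operators generated by subshifts}
\label{sec:op}

We begin with the operators and the standard facts about them that we use.

Let $A$ be a finite set, $A^+$ the set of nonempty words over $A$, and $(X,S)$ a subshift, i.e.\ $X\subseteq A^\Z$ is nonempty, closed and invariant under the shift $S$. Let $\cW\subseteq A^+$ be the set of words occurring in $X$, let $p(n):=\#(\cW\cap A^n)$, and let
\[ h:=\lim_{n\to\infty}\tfrac1n\ln p(n) \]
be the topological entropy. We write $\cE$ for the set of ergodic probability measures on $X$ and $\lambda$ for Lebesgue measure.

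For $a\in A$ let $l_a>0$ and let $\nu_a$ be a finite signed Borel measure on $(0,l_a]$. For $x\in X$ define $s_n$ ($n\in\Z$) by $s_0:=0$, $s_{n+1}-s_n:=l_{x(n)}$, and put
\[ \omega_x:=\sum_{n\in\Z}\delta_{s_n}*\nu_{x(n)}. \]
(Pieces with atoms at both endpoints reduce to this case if one takes the words of length two as a new alphabet.) The set $\Omega$ of all translates of the $\omega_x$ is vaguely compact, being a continuous image of $X\times[0,\max_a l_a]$. Let $H_x=-\Delta+\omega_x$ be defined by its form on $W_2^1(\R)$ as in \cite[Section 2]{LSS}, and let $\Sigma$ be the closure of $\bigcup_{x\in X}\sigma(H_x)$. If $X$ is minimal, then $\sigma(H_x)=\Sigma$ for all $x$ and $\Sigma$ has no isolated points \cite[Section 3]{LSS}; atoms are allowed there.

A \emph{solution} at $z\in\C$ is a continuous $u$ with $-u''+u\omega_x=zu$ in the sense of distributions; see \cite{BR} for the basic theory. We write $u'$ for the right derivative and $U:=(u,u')^\top$, and we use Euclidean norms. Then $U(s_{n+1})=M_z(x(n))U(s_n)$, where $M_z(a)\in SL(2,\C)$ is entire in $z$ and real for real $z$. A word $w=w_0\cdots w_{n-1}\in A^+$ defines points $s_0,\dots,s_n$ and a measure on $(0,s_n]$ in the same way, so we can speak of solutions \emph{along} $w$. Put
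\[ M_z(w):=M_z(w_{n-1})\cdots M_z(w_0),\qquad M_z(n,x):=M_z\bigl(x(0)\cdots x(n-1)\bigr). \]

Let $[u,v]:=uv'-u'v$ and $\Phi_u:=\Im(\overline u u')$. If $u$ and $v$ are solutions at $z$ and $\zeta$, respectively, Green's identity gives
\begin{align}
[u,v](t)-[u,v](s)&=(z-\zeta)\int_s^t uv, \label{eq:green}\\
\Phi_u(s)-\Phi_u(t)&=\Im z\int_s^t|u|^2. \label{eq:flux}
\end{align}
Since $A$ is finite, for each compact set of values of $z$ there is $c>0$ such that all solutions satisfy
\begin{equation}\label{eq:norm}
c\|U(s_n)\|^2\le\int_{s_n}^{s_{n+1}}|u|^2\le c^{-1}\|U(s_n)\|^2.
\end{equation}

For $\P\in\cE$ the Lyapunov exponent per letter is
\[ \gamma_\P(z):=\lim_{n\to\infty}\frac1n\int\ln\|M_z(n,x)\|\,d\P(x)\ge0. \]
The limit is an infimum, so $\gamma_\P$ is upper semicontinuous on $\C$. We set $\cZ_\P:=\{E\in\R;\ \gamma_\P(E)=0\}$.

Sch'nol's theorem and its converse \cite{BLS,BS}, combined with \eqref{eq:norm}, state that $\sigma(H_x)$ is the closure of the set of $E\in\R$ admitting a solution $u\neq0$ which is subexponential, i.e.\ $e^{-\varepsilon|n|}\|U(s_n)\|\to0$ as $|n|\to\infty$ for every $\varepsilon>0$. The following consequence is well known.

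\begin{lemma}\label{lem:bounded}
If $E\in\Sigma$, then for some $x\in X$ there is a real solution at $E$ with $\sup_n\|U(s_n)\|=\|U(0)\|=1$. Moreover, $\cZ_\P\subseteq\Sigma$ for all $\P\in\cE$.
\end{lemma}

\begin{proof}
The set of energies with such a solution is closed, by compactness of $X\times\mathbb S^1$. So we may assume that there is a subexponential solution $u\ne0$ at $E$ for some $x$, and we may take it real. Let $n_\varepsilon$ maximize $e^{-\varepsilon|n|}\|U(s_n)\|$. Then $\|U(s_{n_\varepsilon+n})\|\le e^{\varepsilon|n|}\|U(s_{n_\varepsilon})\|$ for all $n$. Any accumulation point of $(S^{n_\varepsilon}x,\,U(s_{n_\varepsilon})/\|U(s_{n_\varepsilon})\|)$ as $\varepsilon\to0$ gives the required solution.

If $E\in\cZ_\P$, Kingman's theorem for $S$ and $S^{-1}$ shows that all solutions are subexponential for $\P$-a.e.\ $x$.
\end{proof}

\section{Peaks of solutions}
\label{sec:peaks}

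Here we show that a word supports a high peak only at few energies.

\begin{definition}
Let $d>0$. A word $w\in A^n$ has a \emph{peak of height $d$} at $E\in\R$ if there are a real solution $u\ne0$ at $E$ along $w$ and $0<k<n$ with
\[ \|U(s_k)\|^2\ge e^d\max\bigl\{\|U(0)\|^2,\|U(s_n)\|^2\bigr\}. \]
The set $R(w,d)$ of these $E$ is closed, and it decreases as $d$ grows.
\end{definition}

Let $w\in A^n$ and $L:=s_n$. Let $\psi_\pm$ be the solutions at $z$ along $w$ with $\Psi_-(0)=(1,-i)^\top$ and $\Psi_+(L)=(1,i)^\top$. Their Wronskian
\[ D_w(z):=[\psi_-,\psi_+]=\psi_+'(0)+i\psi_+(0)=i\psi_-(L)-\psi_-'(L) \]
is entire and satisfies $|D_w(z)|\le2\|M_z(w)\|$. It plays the role of the inverse transmission coefficient of scattering theory.

\begin{lemma}\label{lem:D}
Let $\Im z\ge0$. Then $|D_w(z)|\ge2$ and $\|M_z(w)\|\le2|D_w(z)|$, and every solution $u$ at $z$ along $w$ satisfies
\[ \int_0^L|u|^2\le-2\bigl(\|U(0)\|^2+\|U(L)\|^2\bigr)\,\Im\frac{D_w'(z)}{D_w(z)}. \]
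In particular, $|D_w(z)|$ increases with $\Im z\ge0$.
\end{lemma}

\begin{proof}
Write $D:=D_w(z)$. By \eqref{eq:flux} we have $\Phi_{\psi_+}\ge1$ and $\Phi_{\psi_-}\le-1$ on $[0,L]$. Since
\[ |D|^2=\|\Psi_+(0)\|^2+2\Phi_{\psi_+}(0)=\|\Psi_-(L)\|^2-2\Phi_{\psi_-}(L) \]
and $\|\Psi_+\|^2\ge2\Phi_{\psi_+}$, we get $|D|\ge2$ and $\|\Psi_+(0)\|,\|\Psi_-(L)\|\le|D|$. Every solution satisfies
\begin{equation}\label{eq:expand}
Du=[u,\psi_+]\,\psi_-+[\psi_-,u]\,\psi_+ .
\end{equation}
Evaluating both Wronskians at $0$ yields $\|U(L)\|\le(|D|+2/|D|)\|U(0)\|$, whence $\|M_z(w)\|\le2|D|$.

Applying \eqref{eq:green} to $\psi_-$ at $z$ and $\psi_+$ at $\zeta$ and letting $\zeta\to z$, we obtain $D_w'(z)=\int_0^L\psi_-\psi_+$. Furthermore,
\[ -\Im\frac{\psi_-\psi_+}{D}
=-\Im\Bigl(\frac{\psi_+'}{\psi_+}-\frac{\psi_-'}{\psi_-}\Bigr)^{-1}
=\frac{\Phi_{\psi_+}|\psi_-|^2-\Phi_{\psi_-}|\psi_+|^2}{|D|^2}
\ge\frac{|\psi_-|^2+|\psi_+|^2}{|D|^2}. \]
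Now evaluate the first Wronskian in \eqref{eq:expand} at $L$ and the second at $0$. The Cauchy--Schwarz inequality gives
\[ |D|^2|u|^2\le2\bigl(\|U(0)\|^2+\|U(L)\|^2\bigr)\bigl(|\psi_-|^2+|\psi_+|^2\bigr), \]
and we integrate over $[0,L]$. Finally, $-\Im(D_w'/D_w)$ is the derivative of $\ln|D_w|$ with respect to $\Im z$.
\end{proof}

\begin{lemma}\label{lem:cover}
For every compact interval $I$ there is $C>0$ such that, for all $w\in A^+$ and $d>0$, the set $R(w,d)\cap I$ is covered by at most $C|w|^2$ intervals of length $e^{-d}$.
\end{lemma}

\begin{proof}
Let $n:=|w|$. The constants below depend only on $I$ and the pieces. We have $\ln|D_w|\le C_1n$ within distance $4$ of $I$, and $\ln|D_w|>0$ on $I$. By Jensen's formula, $D_w$ has at most $C_2n$ zeros within distance $1$ of $I$.

Let $E\in R(w,d)\cap I$, and let $r$ be the minimum of $1$ and the distance from $E$ to the zeros of $D_w$. On the open disc of radius $r$ about $E$ the function $C_1n-\ln|D_w|$ is harmonic and nonnegative, and its value at $E$ is at most $C_1n$. Harnack's inequality gives $|D_w'(E)/D_w(E)|\le2C_1n/r$. On the other hand, $|D_w'(E)/D_w(E)|\ge ce^d/4$ by Lemma \ref{lem:D} and \eqref{eq:norm}. Hence $r\le C_3ne^{-d}$.

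If $C_3ne^{-d}<1$, every such $E$ is within $C_3ne^{-d}$ of one of at most $C_2n$ zeros, and the claim follows. Otherwise $I$ itself is covered by at most $C_3n\lambda(I)+1$ intervals of length $e^{-d}$.
\end{proof}

\section{Cascades and entropy}
\label{sec:count}

This section contains the central estimate, which concerns nested families of peaks.

\begin{definition}
A \emph{cascade} on $w\in\cW$ at $E$ with \emph{heights} $d_1\ge\dots\ge d_r>0$ is a sequence $\cP_1,\dots,\cP_r$ of factorizations of $w$ into nonempty words with the following properties: $\cP_j$ has $j$ factors, $\cP_{j+1}$ arises from $\cP_j$ by cutting one factor in two, and every factor of $\cP_j$ has a peak of height $d_j$ at $E$.

For $G\in\N$ let $\rho_G(E)$ be the supremum of $(d_1+\dots+d_r)/|w|$ over all $w\in\cW$ and all cascades on $w$ at $E$ with $d_r\ge G$, where $\sup\varnothing:=0$. Put $\rho(E):=\inf_G\rho_G(E)$.
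\end{definition}

The suprema do not change if only rational heights are admitted, so $\rho$ is a Borel function.

\begin{proposition}\label{prop:count}
For every $g>0$ we have $\dimH\{E\in\R;\ \rho(E)>g\}\le h/g$.
\end{proposition}

\begin{proof}
Assume the contrary. Then there are a compact interval $I$ and numbers $\alpha,\alpha'$ with
\[ h/g<\alpha<\alpha'<\dimH\{E\in I;\ \rho(E)>g\}. \]
By Frostman's lemma \cite[Theorem 8.8]{Mat} the last set carries a probability measure $\eta$ with $\eta(Q)\le C_0\lambda(Q)^{\alpha'}$ for all intervals $Q$. Put
\[ \varepsilon:=\frac{\alpha g-h}{3},\qquad
\beta_k:=h+\varepsilon+\varepsilon\sum_{i=1}^k i^{-2},\qquad
B:=1+\sum_{w\in\cW}e^{-(h+\varepsilon)|w|}. \]
Then $\beta_k<\alpha g$ and $B<\infty$. With $C$ from Lemma \ref{lem:cover}, fix an integer $\kappa\ge2$ so large that
\begin{equation}\label{eq:kappa}
\frac{4CB}{\varepsilon^{2}}\sum_{k\ge\kappa}k^{-2}<1
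\qquad\text{and}\qquad
2^{\alpha'k^2}\ge C_0\,(k!)^6\,2^{\alpha(k+1)^2}\quad(k\ge\kappa).
\end{equation}

\emph{Step 1: weights.} For $k\ge\kappa$ let $\mathcal D_k$ consist of the intervals $2^{-k^2}[i,i+1)$, $i\in\Z$, of positive $\eta$-measure, and let $\mathcal D_{\kappa-1}:=\{\R\}$. For $k\ge\kappa$, each $Q\in\mathcal D_k$ lies in a unique parent $\hat Q\in\mathcal D_{k-1}$. We say that $w\in A^+$ \emph{fits} $Q$ if $R(w,k^2\ln2)\cap I$ meets $Q$. By Lemma \ref{lem:cover}, $w$ fits at most $2C|w|^2$ members of $\mathcal D_k$.

Let $F^*_\R$ be the indicator function of $\cW$. For $k\ge\kappa$, $Q\in\mathcal D_k$ and $w\in A^+$ define recursively
\[ \Lambda_Q:=\frac{\eta(\hat Q)}{k^6\,\eta(Q)},\qquad
F_Q(w):=\begin{cases}\Lambda_QF^*_{\hat Q}(w)&\text{if $w$ fits $Q$,}\\0&\text{otherwise,}\end{cases} \]
\[ F_Q^*(w):=\sum_{s\ge1}\ \sum_{w=v_1\cdots v_s}F_Q(v_1)\cdots F_Q(v_s),\qquad
Z_Q:=\sum_{w\in A^+}F_Q(w)e^{-\beta_k|w|}. \]
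Call $Q$ \emph{good} if $Z_Q\le\frac12$, and \emph{bad} otherwise. For good $Q$,
\begin{equation}\label{eq:good}
\sum_{w\in A^+}F_Q^*(w)e^{-\beta_k|w|}=\sum_{s\ge1}Z_Q^s\le1.
\end{equation}
We also call $\R\in\mathcal D_{\kappa-1}$ good; in this case the left-hand side of \eqref{eq:good} is at most $B$.

\emph{Step 2: bad intervals are rare.} Let $k\ge\kappa$ and let $P\in\mathcal D_{k-1}$ be good. Since $\beta_k-\beta_{k-1}=\varepsilon k^{-2}$ and $t^2e^{-t}\le1$ for $t\ge0$,
\[ \sum_{Q:\,\hat Q=P}\eta(Q)Z_Q
\le\frac{\eta(P)}{k^6}\sum_{w\in A^+}2C|w|^2e^{-\varepsilon|w|/k^2}F_P^*(w)e^{-\beta_{k-1}|w|}
\le\frac{2CB}{\varepsilon^2k^2}\,\eta(P). \]
So the bad children of $P$ have total measure at most $4CB\varepsilon^{-2}k^{-2}\eta(P)$. By \eqref{eq:kappa}, all bad intervals with a good parent together have measure less than $1$. Hence there is $E\in I$ with $\rho(E)>g$ which lies in a good interval $Q_k\in\mathcal D_k$ for every $k\ge\kappa$.

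\emph{Step 3: cascades have large weight.} Consider a cascade on $w\in\cW$ at $E$ with $d_r\ge\kappa^2\ln2$. Let $k_j$ be the largest integer with $k_j^2\ln2\le d_j$, so that $k_1\ge\dots\ge k_r\ge\kappa$. For $\kappa\le k\le k_1$ let $n_k:=\#\{j;\ k_j\ge k\}$. Each of the $n_k$ factors of $\cP_{n_k}$ belongs to $\cW$ and fits $Q_k$, because $d_{n_k}\ge k^2\ln2$. If $k>\kappa$, it is also a product of one or more consecutive factors of $\cP_{n_{k-1}}$. By induction on $k$,
\[ \prod_{v\in\cP_{n_k}}F_{Q_k}(v)\ge\prod_{i=\kappa}^k\Lambda_{Q_i}^{n_i}, \]
where factors are counted with multiplicity. Taking $k=k_1$ and using \eqref{eq:kappa}, we find
\[ F^*_{Q_{k_1}}(w)\ge\prod_{j=1}^r\prod_{i=\kappa}^{k_j}\Lambda_{Q_i}
\ge\prod_{j=1}^r\frac{1}{(k_j!)^6\,\eta(Q_{k_j})}
\ge\prod_{j=1}^r2^{\alpha(k_j+1)^2}\ge e^{\alpha(d_1+\dots+d_r)}. \]
But $F^*_{Q_{k_1}}(w)\le e^{\alpha g|w|}$ by \eqref{eq:good}. Thus $d_1+\dots+d_r\le g|w|$ for every such cascade, which contradicts $\rho(E)>g$.
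\end{proof}

\section{Characterization of the spectrum}
\label{sec:spec}

We now extract cascades from bounded solutions. The first lemma is the pairing of maxima and minima familiar from rainflow counting and persistent homology.

\begin{lemma}\label{lem:pair}
Let $r\ge1$ and $t_0<\dots<t_{2r}$, and let $y$ be a real function on these points with
\[ y(t_0)<y(t_1)>y(t_2)<\dots>y(t_{2r}),\qquad y(t_0)=y(t_{2r})=\min y. \]
Put $\delta_i:=|y(t_{i+1})-y(t_i)|$. Then there are $d_1\ge\dots\ge d_r=\min_i\delta_i$ with $2\sum_jd_j=\sum_i\delta_i$, and successively finer partitions $\cP_1,\dots,\cP_r$ of $[t_0,t_{2r}]$, such that $\cP_j$ consists of $j$ intervals with endpoints among the $t_{2i}$, each containing a point where $y$ exceeds its values at both endpoints by at least $d_j$.
\end{lemma}

\begin{proof}
Let $\cP_r$ consist of the intervals $[t_{2i},t_{2i+2}]$. If $r=1$, then $\delta_0=\delta_1$ and we are done. Let $r\ge2$. As $\delta_1\le\delta_0$ and $\delta_{2r-2}\le\delta_{2r-1}$, we have $d_r=\delta_i$ for some $1\le i\le2r-2$. Delete $t_i$ and $t_{i+1}$. This replaces three consecutive steps by one step in the direction of the first, of size $\delta_{i-1}-\delta_i+\delta_{i+1}\ge d_r$. The remaining points satisfy the hypotheses with $r-1$, all their steps are at least $d_r$, and the sum of the steps has dropped by $2d_r$. The assertion follows by induction.
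\end{proof}

\begin{proposition}\label{prop:lower}
For every $E\in\Sigma$ there is $\P\in\cE$ with $\gamma_\P(E)\le\rho(E)$.
\end{proposition}

\begin{proof}
Take $x$ and $u$ from Lemma \ref{lem:bounded} and let $y(n):=\ln\|U(s_n)\|^2$. Then $y\le y(0)=0$ and $y$ has bounded increments. There are $K\ge0$ and integer intervals $[p_k,q_k]$ with $n_k:=q_k-p_k\to\infty$ such that
\[ \ell_k:=\max\{y(p_k),y(q_k)\}\le K+\min_{[p_k,q_k]}y. \]
Indeed, if $y$ is bounded on a half-line, take intervals inside it. Otherwise let $p_k<0<q_k$ be the integers closest to $0$ at which $y<-k$.

The points $(S^nx,\,U(s_n)/\|U(s_n)\|)$ form an orbit of the homeomorphism of $X\times\mathbb S^1$ induced by $S$ and $M_E$. After passing to a subsequence, their empirical measures over $p_k\le n<q_k$ converge to an invariant measure $\hat\mu$. Let $\mu$ be its projection to $X$, and put
\[ a_m:=\frac1m\int\bigl|\ln\|M_E(m,\xi)v\|^2\bigr|\,d\hat\mu(\xi,v)\qquad(m\in\N). \]
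By Oseledets' theorem, for $\mu$-a.e.\ $\xi$ the limit $\chi(\xi):=\lim_m\frac1m\ln\|M_E(m,\xi)\|$ exists, and for \emph{every} $v\in\mathbb S^1$ the sequence $\frac1m\ln\|M_E(m,\xi)v\|$ tends to $\chi(\xi)$ or $-\chi(\xi)$. By dominated convergence, $a_m\to2\int\chi\,d\mu$. The ergodic decomposition of $\mu$ provides $\P\in\cE$ with $\gamma_\P(E)\le\int\chi\,d\mu$. It therefore suffices to prove
\begin{equation}\label{eq:am}
\rho_G(E)\ge\frac{a_m}{2}-\frac{K+G}{m}\qquad(m,G\in\N).
\end{equation}

Fix $m$ and $G$ for which the right-hand side is positive. As $k\to\infty$,
\[ \sum_{n=p_k}^{q_k-m}|y(n+m)-y(n)|=(ma_m+o(1))\,n_k. \]
Choose a residue class modulo $m$ contributing at least the fraction $1/m$ of this sum. Let $T_k$ consist of its members in $[p_k,q_k]$ together with $p_k$ and $q_k$, so that $\#T_k\le n_k/m+3$. On $[p_k,q_k]$ the function $y_k:=\max\{y,\ell_k\}$ satisfies $0\le y_k-y\le K$, and it takes its minimum at both endpoints. Its total variation $V_k$ along $T_k$ is thus at least $(a_m-K/m+o(1))n_k$, which is positive for large $k$.

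Take a minimal subset of $T_k$ which contains $p_k,q_k$ and along which $y_k$ still has variation $V_k$. All its interior points are strict local extrema, so Lemma \ref{lem:pair} applies to $y_k$ on this subset. If $y_k(t)\ge y_k(t')+d$ with $d>0$, then $y(t)=y_k(t)$ and hence $y(t)\ge y(t')+d$. We thus obtain a cascade on $x(p_k)\cdots x(q_k-1)$ at $E$ with fewer than $\#T_k$ heights, whose sum is $V_k/2$. Discarding the factorizations with $d_j<G$ lowers this sum by at most $G\,\#T_k$. Dividing by $n_k$ and letting $k\to\infty$ gives \eqref{eq:am}.
\end{proof}

\begin{theorem}\label{thm:spec}
Let $(X,S)$ be any subshift. Then, for all $g>0$,
\[ \dimH\{E\in\Sigma;\ \gamma_\P(E)>g\text{ for all }\P\in\cE\}\le\frac hg. \]
If $h=0$, there is a set $\mathcal N$ of Hausdorff dimension zero such that
\[ \Sigma=\mathcal N\cup\bigcup_{\P\in\cE}\cZ_\P. \]
\end{theorem}

\begin{proof}
The first assertion follows from Propositions \ref{prop:lower} and \ref{prop:count}. If $h=0$, then $\mathcal N:=\{E\in\Sigma;\ \rho(E)>0\}$ is a countable union of sets of dimension zero by Proposition \ref{prop:count}. The identity follows from Proposition \ref{prop:lower} and Lemma \ref{lem:bounded}.
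\end{proof}

\begin{remark}
For a uniquely ergodic subshift of arbitrary entropy the theorem gives $\gamma_\P(E)\le h$ for Lebesgue-a.e.\ $E\in\Sigma$.
\end{remark}

\section{Zeros of the Lyapunov exponent}
\label{sec:zeros}

Our next goal is $\lambda(\cZ_\P)=0$. In \cite{LSS} this is derived for atomless potentials with the simple finite decomposition property of \cite{KLS}. We assume neither and therefore give the details.

For $z\in\C^+:=\{z;\ \Im z>0\}$ let $u_+\neq0$ be a solution which is square integrable at $+\infty$, and let $m(z,x):=u_+'(0)/u_+(0)\in\C^+$ be the Weyl function. It is continuous in $x$, since we are in the limit point case and each Weyl disc depends on finitely many letters only. The next lemma is Kotani's argument \cite{Kot1}.

\begin{lemma}\label{lem:kotani}
Let $\P\in\cE$. There is $x\in X$ such that $m(E+i0,x)\in\C^+$ for a.e.\ $E\in\cZ_\P$.
\end{lemma}

\begin{proof}
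By Lemma \ref{lem:D}, the functions $\frac1n\int\ln|D_{x(0)\cdots x(n-1)}(z)|\,d\P(x)$ on $\C^+$ are harmonic, locally uniformly bounded and increasing in $\Im z$, and they converge to $\gamma_\P$. Hence the derivative of $\gamma_\P$ with respect to $\Im z$ is a nonnegative harmonic function, and so it has finite vertical limits almost everywhere on $\R$. For $E\in\cZ_\P$, upper semicontinuity gives $\gamma_\P(E+i\varepsilon)\to0$ as $\varepsilon\downarrow0$. Therefore $\gamma_\P(E+i\varepsilon)=O(\varepsilon)$ for a.e.\ $E\in\cZ_\P$.

Fix such an $E$ and let $z=E+i\varepsilon$ with $0<\varepsilon\le1$. Write $\Phi:=\Phi_{u_+}>0$ and
\[ q(z,x):=\frac{\|U_+(0)\|^2}{\Phi(0)}=\frac{1+|m(z,x)|^2}{\Im m(z,x)},\qquad
\varphi(x):=\ln\frac{\Phi(0)}{\Phi(s_1)}. \]
By \eqref{eq:flux} and \eqref{eq:norm}, $\varphi(x)\ge1-\Phi(s_1)/\Phi(0)\ge c\varepsilon q(z,x)$. Also,
\[ \Phi(0)\le\|U_+(0)\|^2\le\|M_z(n,x)\|^2\,q(z,S^nx)\,\Phi(s_n), \]
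so that $\sum_{k=0}^{n-1}\varphi(S^kx)\le2\ln\|M_z(n,x)\|+\ln\max_X q(z,\cdot)$. Integrating, dividing by $n$ and letting $n\to\infty$, we get
\[ c\varepsilon\int q(z,x)\,d\P(x)\le2\gamma_\P(z)=O(\varepsilon). \]
By Fatou's lemma, $\liminf_{\varepsilon\downarrow0}q(E+i\varepsilon,x)<\infty$ for $\P$-a.e.\ $x$. By Fubini's theorem there is an $x$ for which this holds at a.e.\ $E\in\cZ_\P$. As $m(\cdot,x)$ has finite boundary values almost everywhere, the claim follows.
\end{proof}

We use the following part of Remling's theory, which he develops for signed measures, atoms included.

\begin{theorem}[{\cite[Section 4]{Rem}}]\label{thm:remling}
Suppose that $m(E+i0,x)\in\C^+$ for all $E$ in a Borel set $B$ with $\lambda(B)>0$. Then all vague limit points of $\omega_x(\cdot+t)$ as $t\to\infty$ are reflectionless on $B$, and any two of them which agree on $(-\infty,0)$ are equal.
\end{theorem}

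\begin{lemma}\label{lem:periodic}
Let $X$ be minimal, and suppose that any two elements of $\Omega$ which agree on $(-\infty,0)$ are equal. Then every $\omega\in\Omega$ is periodic.
\end{lemma}

\begin{proof}
We may assume that $\omega$ is not a multiple of $\lambda$. Choose $r>1$ such that it is not a multiple of $\lambda$ on $J:=(-r+1,r-1)$, and let
\[ K:=\{\omega'\in\Omega;\ \omega'=\omega\text{ on }(-r,r)\}. \]
If $\omega'$ and $\omega'(\cdot+\tau)$ lie in $K$ and $0<\tau<1$, then $\omega(\cdot+\tau)=\omega$ on $J$. Such $\tau$ are bounded away from $0$, since otherwise the distributional derivative of $\omega$ would vanish on $J$. Each element of $K$ has the form $\omega_x(\cdot+t)$ with $0\le t\le\max_al_a$. For $R\ge r$ its restriction to $(-R,R)$ is determined by $t$ and a central block of $x$ of fixed length, and by the preceding observation each block admits only finitely many $t$. So the elements of $K$ have only finitely many restrictions to any bounded interval.

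By minimality there is $G>1$ such that for each $\omega'\in\Omega$ we have $\omega'(\cdot+\tau)\in K$ for some $\tau\in[1,G]$. Moreover, there is $L\ge r$ such that elements of $K$ which agree on $(-L,r)$ also agree on $(-L,r+G)$. Otherwise, take an offending pair for each integer $L\ge r$ and pass to a subsequence which is eventually constant on every bounded interval. The two limits lie in $\Omega$, agree on $(-\infty,r)$ and differ on $[r,r+G)$, contrary to the hypothesis.

By finiteness there are $t<t'$ such that $\omega(\cdot+t)$ and $\omega(\cdot+t')$ lie in $K$ and agree on $(-L,r)$, hence on $(-L,r+G)$. After translation by a suitable $\tau\in[1,G]$ they again both lie in $K$ and agree on $(-L,r)$. Iterating, we see that they agree on $(0,\infty)$. By minimality every bounded piece of $\omega$ recurs arbitrarily far to the right, so $\omega$ has period $t'-t$.
\end{proof}

\begin{theorem}\label{thm:zeros}
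If no $\omega_x$ is periodic, then $\lambda(\cZ_\P)=0$ for every $\P\in\cE$.
\end{theorem}

\begin{proof}
Suppose $\lambda(\cZ_\P)>0$ and take $x$ from Lemma \ref{lem:kotani}. The set of limit points of $S^nx$ as $n\to\infty$ contains a minimal subshift $X'$. All translates of the $\omega_{x'}$ with $x'\in X'$ are limit points of $\omega_x(\cdot+t)$ as $t\to\infty$. By Theorem \ref{thm:remling}, Lemma \ref{lem:periodic} applies to $X'$ and yields a periodic potential.
\end{proof}

\section{Cantor spectra of zero measure}
\label{sec:cantor}

The pieces of the argument can now be put together.

\begin{theorem}\label{thm:main}
Let $(X,S)$ be a subshift with zero topological entropy and at most countably many ergodic measures. Let the $\nu_a$ be arbitrary finite signed measures, and assume that no $\omega_x$ is periodic. Then $\Sigma$ agrees with $\bigcup_{\P\in\cE}\cZ_\P$ up to a set of Hausdorff dimension zero, and $\lambda(\Sigma)=0$. If $X$ is minimal, then $\sigma(H_x)=\Sigma$ is a Cantor set of zero Lebesgue measure for every $x\in X$.
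\end{theorem}

\begin{proof}
By Theorems \ref{thm:spec} and \ref{thm:zeros}, $\Sigma$ is a countable union of null sets. Being closed, it is nowhere dense. In the minimal case it is the common spectrum and has no isolated points, as recalled in Section \ref{sec:op}.
\end{proof}

\begin{remark}
For minimal $X$, either all $\omega_x$ are periodic or none is, so our aperiodicity assumption is that of \cite{LSS}. A minimal subshift with $\liminf p(n)/n<\infty$ has zero entropy and finitely many ergodic measures \cite{Bos}. This includes all Arnoux--Rauzy subshifts and the natural codings of all minimal interval exchanges. It also includes the minimal subshifts with (B), since some word of length $n$ has measure at most $1/p(n)$. Thus Theorem \ref{thm:main} contains the zero measure Cantor spectrum of \cite[Theorem 8.4]{LSS}. The exact identity $\Sigma=\cZ_\P$ proved there under (B) is claimed in our generality only up to dimension zero.
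\end{remark}

\begin{theorem}\label{thm:discrete}
Let $V\colon A\to\R$. Theorems \ref{thm:spec} and \ref{thm:main} hold, with $V\circ x$ in place of $\omega_x$, for the operators in $\ell_2(\Z)$ given by
\[ (H_xu)(n)=u(n+1)+u(n-1)+V(x(n))u(n). \]
\end{theorem}

\begin{proof}
Put $s_n:=n$, read $u'(n)$ as $u(n-1)$, and read $\int_s^t$ as $\sum_{s\le n<t}$. Then \eqref{eq:green} and \eqref{eq:flux} hold, and with them Lemma \ref{lem:D}. The proof of Lemma \ref{lem:cover} uses \eqref{eq:norm} only in the form $\int_0^L|u|^2\ge c\|U(s_k)\|^2$ for $0<k<n$, which now holds with $c=1$. Sch'nol's theorem, its converse and the facts on minimal subshifts quoted in Section \ref{sec:op} are classical on $\Z$. So Lemma \ref{lem:bounded} and Sections \ref{sec:count} and \ref{sec:spec} apply unchanged. Theorem \ref{thm:zeros} is replaced by Kotani's theorem \cite{Kot2}: an ergodic potential on $\Z$ with finitely many values is either almost surely periodic or has positive Lyapunov exponent at almost every energy.
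\end{proof}

We turn to examples whose complexity need not be linear.

\begin{corollary}
Let $T$ be a uniquely ergodic homeomorphism of a compact metric space $Y$ whose invariant measure $\mu$ has zero entropy and is ergodic for $T^q$ for all $q\in\N$. Let $f\colon Y\to\R$ take finitely many values, be continuous at $\mu$-a.e.\ point, and not be $\mu$-a.e.\ constant. Then, for every $y\in Y$, both $-\Delta+\sum_nf(T^ny)\delta_n$ in $L_2(\R)$ and the discrete operator with potential $f(T^ny)$ have spectrum of zero Lebesgue measure.
\end{corollary}

\begin{proof}
Let $A:=f(Y)$ and let $X$ be the closure of the set of sequences $(f(T^ny))_{n\in\Z}$, $y\in Y$. The set of $y$ whose sequence shows a given word at the origin has $\mu$-null boundary, so the ergodic averages of its indicator function converge uniformly on $Y$. Hence $X$ is uniquely ergodic, and its invariant measure is the image of $\mu$. This factor of $\mu$ has zero entropy, so $h=0$ by the variational principle. A periodic orbit in $X$ would carry the invariant measure. Then $f\circ T^q=f$ a.e.\ for some $q\in\N$, which is excluded. Now apply Theorem \ref{thm:main} with $l_a=1$, $\nu_a=a\delta_1$, and Theorem \ref{thm:discrete} with $V(a)=a$.
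\end{proof}

The corollary applies to every minimal translation of $\R^d/\Z^d$ and every minimal skew-shift. For instance, the potential $b\,\mathbf 1_{[0,1/2)}(n^2\theta \bmod 1)$ has spectrum of measure zero for every irrational $\theta$ and every $b\ne0$.

\appendix

\section{Spectra of positive measure}

We show that both assumptions on the subshift in Theorem \ref{thm:main} are needed, even for minimal $X$. We take $l_a=1$ and $\nu_a=\tau_a\delta_1$ with pairwise distinct $\tau_a$, so that $\omega_x$ is periodic only if $x$ is. Given sets $W_k$ of words, the subshift \emph{generated} by them consists of the sequences all of whose subwords occur in words of $\bigcup_kW_k$.

The first example is that of \cite[Theorem 1]{ADZ}, with exponents chosen so that the entropy vanishes.

\begin{proposition}
Let $A=\{0,1\}$ and $\tau_a=a$. There is an infinite minimal subshift with $h=0$ and $\lambda(\Sigma)>0$. The same holds on $\Z$ with $V(a)=a$.
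\end{proposition}

\begin{proof}
Let $\mathcal B(w):=\{E\in(0,1);\ |\tr M_E(w)|<2\}$ and $W_1:=\{0,1\}$. Given $W_k$, put $\Sigma_k:=\bigcup_{w\in W_k}\mathcal B(w)$ and let $v_k$ be a concatenation of all words of $W_k$. Note that $\Sigma_1=(0,1)$.

Since $\tr M_z(w)$ is a nonconstant entire function, $M_E(w)$ is conjugate to an irrational rotation for a.e.\ $E\in\mathcal B(w)$. If $R_\theta$ is the rotation by $\theta$, then $\tr(R_{\theta+\pi}M)=-\tr(R_\theta M)$ for every real matrix $M$, so this trace vanishes for some $\theta$. Hence, for these $E$, the set of $j\in\N$ with $E\in\mathcal B(v_kw^j)$ has bounded gaps. So there is $N_k\ge2$ such that, for every $L_k\in\N$, the choice
\[ W_{k+1}:=\{v_kw^j;\ w\in W_k,\ L_k<j\le L_k+N_k\} \]
gives $\lambda(\Sigma_k\setminus\Sigma_{k+1})\le2^{-k-1}$. We take $L_k\ge2+k\ln(N_k\,\#W_k)$.

Every word of $W_{k+1}$ is a concatenation of words of $W_k$ and contains all of them. Thus the generated subshift $X$ is minimal, and $h\le L_k^{-1}\ln\#W_{k+1}\le1/k$ for all $k$.

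Suppose $X$ were a periodic orbit with least period $q$. For large $k$ the words $w\in W_k$ share a prefix of length $q$ and satisfy $ww\in\cW$, so they are powers of a single word. If $v_kw^j$ and $v_kw^{j+1}$ are powers of that word, so is $w$. Descending to $W_1$ we reach a contradiction.

Let $E\in\bigcap_k\Sigma_k$, a set of measure at least $\frac12$. For $w\in W_k$ with $E\in\mathcal B(w)$, an eigenvector of $M_E(w)$ gives a solution along $www\in\cW$ for which $\|U(s_n)\|$ has period $|w|$. Centre and normalize it at a maximum in the middle copy of $w$, and let $k\to\infty$ along a subsequence. This produces a nonzero bounded solution for some $x\in X$, so $E\in\Sigma$.
\end{proof}

The second example combines Grillenberger's permutation construction \cite{Gri} with the transversality method for self-similar sets, cf.\ \cite{PS}.

\begin{proposition}
There are an infinite strictly ergodic subshift and pairwise distinct $\tau_a$ such that $\lambda(\Sigma)>0$. The same holds on $\Z$ for some injective $V$.
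\end{proposition}

\begin{proof}
Let $A:=\{0,\dots,N\}$ with $N\ge e\cdot200^6$, let $\cQ:=[-1,1]\times[10,11]^N\subseteq\R^A$ and $J:=[-\frac12,\frac12]$. For $b\in\cQ$ we study
\begin{equation}\label{eq:rec}
u(n+1)+u(n-1)=b_{x(n)}u(n).
\end{equation}
Put $f_a(b,\zeta):=1/(b_a-\zeta)$ and $f_w:=f_{w_1}\circ\dots\circ f_{w_n}$ for $w=w_1\cdots w_n$; compositions always refer to $\zeta$. If $u$ solves \eqref{eq:rec} along $w$ and $u(n+1)/u(n)=\zeta\in J$, then $|u(0)|\le12^n|u(n)|$ and, provided $u(0)\neq0$,
\begin{equation}\label{eq:deriv}
f_w(b,\zeta)=\frac{u(1)}{u(0)},\qquad \partial_\zeta f_w(b,\zeta)=\frac{u(n)^2}{u(0)^2}\ge144^{-n}.
\end{equation}
Call $g\colon\cQ\times J\to[0,\frac14]$ an \emph{$n$-map} if it is $\frac1{10}$-Lipschitz for the maximum norm and its difference quotients in $\zeta$ are at least $144^{-n}$. For $a\ne0$, $g_a:=f_a$ is a $1$-map. The composition of an $n$-map and an $n'$-map is an $(n+n')$-map.

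\emph{Step 1: the words.} Write $\tilde w$ for the reversal of $w$. We construct compact sets $\cQ_k\subseteq\cQ$, sets $W_k$ of words of a common length $T_k$ which are closed under reversal, and palindromes $B_k$. The words of $W_k$ will be concatenations of \emph{blocks}, namely nonzero letters and $B_1,\dots,B_{k-1}$, with the $B_i$ at the same positions in all of them. Each $B_i$ comes with a $|B_i|$-map $g_{B_i}$ equal to $f_{B_i}$ on $\cQ_{i+1}\times J$. For $w\in W_k$, let $g_w$ be the composition of the maps of its blocks.

Start with $W_1:=\{1,\dots,N\}$ and $\cQ_1:=\cQ$. Given $W_k$ and $\cQ_k$, fix $v\in W_k$. Let $c'$ be a concatenation of all words $\tilde w0w$ with $w\in W_k$, and let $c$ be $c'$ followed by its reversal. For $b\in\cQ_k$ the M\"obius maps $f_v$ and $f_{\tilde v}$ are hyperbolic, and their iterates contract $J$ to their attracting fixed points, which lie in $[0,\frac14]$. If $f_c$ sends the attracting point of $f_{\tilde v}$ to the repelling point of $f_v$, then \eqref{eq:rec} has a nonzero $\ell_2$-solution along $\cdots vvc\tilde v\tilde v\cdots$. On each line parallel to $(1,\dots,1)$ this happens for only countably many $b$, as they correspond to eigenvalues of one self-adjoint operator. So for a.e.\ $b\in\cQ_k$ we have $f_{v^rc\tilde v^r}(b,J)\subseteq(-\frac12,\frac12)$ for all large $r$.

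Fix $r$ such that this inclusion holds on a compact set $\cQ_{k+1}\subseteq\cQ_k$ with $\operatorname{vol}(\cQ_k\setminus\cQ_{k+1})\le10^{-4}2^{-k}$. It then holds on a neighbourhood of $\cQ_{k+1}$. Let $\chi\colon\R^A\to[0,1]$ be smooth, compactly supported in this neighbourhood and equal to $1$ on $\cQ_{k+1}$. Then
\[ F(b,\zeta):=\chi(b)f_{v^rc\tilde v^r}(b,\zeta)+(1-\chi(b))\zeta \]
is a Lipschitz map $\cQ\times J\to J$, and $\partial_\zeta F\ge144^{-|v^rc\tilde v^r|}$ by \eqref{eq:deriv}. Composing with $g_v$ from the left turns a Lipschitz constant $K$ into at most $\frac1{10}\max\{1,K\}$. Hence, for large $s$, the word $B_k:=v^{r+s}c\,\tilde v^{r+s}$ and the map $g_{B_k}:=g_v^s\circ F\circ g_{\tilde v}^s$ are as required. Let $W_{k+1}$ consist of all words
\[ P_1\cdots P_R\,B_k\,P_{R+1}\cdots P_{2R}, \]
where each $P_i$ lists every word of $W_k$ exactly once, in any order, and $R=R_k$ is so large that $|B_k|\le2^{-k-1}T_{k+1}$.

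\emph{Step 2: the subshift.} Let $X$ be generated by the $W_k$. For $j>k$, each word of $W_j$ consists of words of $W_k$ and isolated zeros, and it contains all words of $W_k$. So $X$ is minimal. All words of $W_{k+1}$ are made of the same words of $W_k$ with the same multiplicities. Hence the frequencies of a fixed word $w$ in any two sufficiently long words of $\cW$ differ by $O(|w|/T_k)$, and $X$ is uniquely ergodic.

For $N_k:=\#W_k$ we have $N_{k+1}=(N_k!)^{2R_k}$, so $N_{k+1}/e\ge(N_k/e)^{2R_kN_k}$. Since $2R_kN_kT_k\ge(1-2^{-k-1})T_{k+1}$, it follows that
\[ N_k/e\ge(N/e)^{T_k/2}\ge200^{3T_k}. \]
In particular, $X$ is infinite.

Let $Y$ be the compact set of one-sided sequences whose prefix of length $T_k$ lies in $W_k$ for every $k$. Then $\tilde y0y\in X$ for $y\in Y$. The uniform distributions on the $W_k$ are consistent and define a probability measure $\pi$ on $Y$. If $T_k\le n<T_{k+1}$, a prefix of length $n$ determines the first $j:=\min\{\lfloor n/T_k\rfloor,R_kN_k\}$ entries of a sequence of independent uniform permutations of $W_k$, and $jT_k\ge n/3$. As $N_k!/(N_k-i)!\ge(N_k/e)^i$ for $0\le i\le N_k$, this prefix has probability at most $(e/N_k)^j\le200^{-n}$.

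\emph{Step 3: the parameters.} For $y\in Y$ with blocks $y^{(1)},y^{(2)},\dots$ let
\[ m_y(b):=\lim_{n\to\infty}g_{y^{(1)}}\circ\dots\circ g_{y^{(n)}}(b,0),\qquad
\Theta_y(b):=b_0-2m_y(b). \]
The function $m_y(b)$ takes values in $[0,\frac14]$, is continuous in $(y,b)$ and is $\frac1{10}$-Lipschitz in $b$. For $0<\delta\le1$ put $\varphi_\delta(b):=\pi\{y;\ |\Theta_y(b)|\le\delta\}$. As a function of $b_0$, $\Theta_y$ is $\frac65$-Lipschitz and has a zero in $[0,\frac12]$. Therefore $\int_\cQ\varphi_\delta\ge\delta$.

Suppose that $y,y'\in Y$ first differ at position $n+1$. Their letters $a\ne a'$ at this position are blocks. Let $m,m'$ be the functions defined like $m_y$ by the subsequent blocks of $y,y'$, and let $\Gamma:=b_a-b_{a'}-m+m'$. Then $|m_y-m_{y'}|\ge144^{-n-1}|\Gamma|$. So $|\Theta_y|,|\Theta_{y'}|\le\delta$ implies $|\Gamma|\le144^{n+1}\delta$. With the other coordinates fixed, $(b_0,b_a)\mapsto(\Theta_y,\Gamma)$ differs from the identity by a $\frac15$-Lipschitz map, so it has a $\frac54$-Lipschitz inverse. The set where $|\Theta_y|,|\Theta_{y'}|\le\delta$ therefore has volume at most $7\cdot144^{n+1}\delta^2$, and
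\[ \int_\cQ\varphi_\delta^2\le7\delta^2\sum_{n\ge0}144^{n+1}200^{-n}=3600\,\delta^2. \]
By the Cauchy--Schwarz inequality, $\{b;\ \min_y|\Theta_y(b)|\le\delta\}$ has volume at least $1/3600$. Let $\delta\downarrow0$. Since $1/3600>10^{-4}$, the compact set
\[ \mathcal G:=\Bigl\{b\in\bigcap_k\cQ_k;\ \Theta_y(b)=0\text{ for some }y\in Y\Bigr\} \]
has positive volume.

\emph{Step 4: the spectrum.} Let $b\in\mathcal G$ and $\Theta_y(b)=0$. The solution along $y$ with $u(0)=1$, $u(1)=m_y(b)$ extends evenly to a solution of \eqref{eq:rec} for $x=\tilde y0y$. If the $n$-th block of $y$ ends at $t$, then $u(t+1)^2\le u(t)^2\le10^{-n}$ by \eqref{eq:deriv}.

On $\Z$, \eqref{eq:rec} is the eigenvalue equation with $b_a=E-V(a)$. On $\R$, for $E=\kappa^2$ with $0<\kappa<3$, solutions correspond bijectively, via $n\mapsto u(n+1)$, to solutions of \eqref{eq:rec} with $b_a=2\cos\kappa+\tau_a\kappa^{-1}\sin\kappa$. In both cases we cut the solution off between two consecutive sites where it is small, on either side of the origin. This gives approximate eigenfunctions, so $E\in\Sigma$ whenever $b\in\mathcal G$. For fixed $E$, the vector $b$ depends on $V$, respectively $\tau$, through an affine bijection of $\R^A$. By Fubini's theorem, $\lambda(\Sigma)>0$ for a set of $V$, respectively $\tau$, of positive volume, and we may choose one with pairwise distinct entries.
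\end{proof}

\begin{thebibliography}{99}

\bibitem{ADZ} A.~Avila, D.~Damanik and Zhenghe Zhang, Singular density of states measure for subshift and quasi-periodic Schr\"odinger operators, Comm. Math. Phys. 330 (2014), 469--498.

\bibitem{BandSofer} R.~Band and G.~Sofer, Zero measure Cantor spectrum for aperiodic metric tiling graphs, arXiv:2610.02650.

\bibitem{BIST} J.~Bellissard, B.~Iochum, E.~Scoppola and D.~Testard, Spectral properties of one-dimensional quasi-crystals, Comm. Math. Phys. 125 (1989), 527--543.

\bibitem{BR} A.~Ben Amor and C.~Remling, Direct and inverse spectral theory of one-dimensional Schr\"odinger operators with measures, Integral Equations Operator Theory 52 (2005), 395--417.

\bibitem{Bos} M.~Boshernitzan, A unique ergodicity of minimal symbolic flows with linear block growth, J. Analyse Math. 44 (1984/85), 77--96.

\bibitem{BLS} A.~Boutet de Monvel, D.~Lenz and P.~Stollmann, Sch'nol's theorem for strongly local forms, Israel J. Math. 173 (2009), 189--211.

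\bibitem{BS} A.~Boutet de Monvel and P.~Stollmann, Eigenfunction expansions for generators of Dirichlet forms, J. Reine Angew. Math. 561 (2003), 131--144.

\bibitem{CDFG} J.~Chaika, D.~Damanik, J.~Fillman and P.~Gohlke, Zero measure spectrum for multi-frequency Schr\"odinger operators, J. Spectr. Theory 12 (2022), 573--590.

\bibitem{Dam} D.~Damanik, Strictly ergodic subshifts and associated operators, Proc. Sympos. Pure Math. 76, Amer. Math. Soc., 2007; arXiv:math/0509197.

\bibitem{DFG} D.~Damanik, J.~Fillman and A.~Gorodetski, Continuum Schr\"odinger operators associated with aperiodic subshifts, Ann. Henri Poincar\'e 15 (2014), 1123--1144.

\bibitem{DL1} D.~Damanik and D.~Lenz, A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem, Duke Math. J. 133 (2006), 95--123.

\bibitem{DL2} D.~Damanik and D.~Lenz, Zero-measure Cantor spectrum for Schr\"odinger operators with low-complexity potentials, J. Math. Pures Appl. 85 (2006), 671--686.

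\bibitem{GLNS} R.~Grigorchuk, D.~Lenz, T.~Nagnibeda and D.~Sell, Subshifts with leading sequences, uniformity of cocycles and spectra of Schreier graphs, Adv. Math. 407 (2022).

\bibitem{Gri} C.~Grillenberger, Constructions of strictly ergodic systems I. Given entropy, Z. Wahrsch. Verw. Gebiete 25 (1973), 323--334.

\bibitem{KLS} S.~Klassert, D.~Lenz and P.~Stollmann, Delone measures of finite local complexity and applications to spectral theory of one-dimensional continuum models of quasicrystals, Discrete Contin. Dyn. Syst. 29 (2011), 1553--1571.

\bibitem{Kot1} S.~Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984, 225--247.

\bibitem{Kot2} S.~Kotani, Jacobi matrices with random potentials taking finitely many values, Rev. Math. Phys. 1 (1989), 129--133.

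\bibitem{Lenz} D.~Lenz, Singular spectrum of Lebesgue measure zero for one-dimensional quasicrystals, Comm. Math. Phys. 227 (2002), 119--130.

\bibitem{LSS} D.~Lenz, C.~Seifert and P.~Stollmann, Zero measure Cantor spectra for continuum one-dimensional quasicrystals, J. Differential Equations 256 (2014), 1905--1926; arXiv:1308.3431.

\bibitem{LQ} Q.-H.~Liu and Y.-H.~Qu, Uniform convergence of Schr\"odinger cocycles over simple Toeplitz subshift, Ann. Henri Poincar\'e 12 (2011), 153--172.

\bibitem{Mat} P.~Mattila, Geometry of Sets and Measures in Euclidean Spaces, Cambridge University Press, 1995.

\bibitem{PS} Y.~Peres and B.~Solomyak, Absolute continuity of Bernoulli convolutions, a simple proof, Math. Res. Lett. 3 (1996), 231--239.

\bibitem{Rem} C.~Remling, The absolutely continuous spectrum of one-dimensional Schr\"odinger operators, Math. Phys. Anal. Geom. 10 (2007), 359--373; arXiv:0710.4128.

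\bibitem{Suto} A.~S\"ut\H{o}, Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian, J. Stat. Phys. 56 (1989), 525--531.

\bibitem{Zhang} Zhiyuan Zhang, On the spectrums of ergodic Schr\"odinger operators with finitely valued potentials, arXiv:1502.02317.

\end{thebibliography}

\end{document}
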